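\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\def\AA{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}

\title[Retract rationality of cubic hypersurfaces]{Retract rationality of cubic direct sums and of cubic fourfolds of discriminant 18}
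\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two classes of smooth cubic hypersurfaces are retract rational. The first consists of the cubics that contain a line and whose equation is a direct sum of at least four forms, or has a ternary summand in Hesse form, over any field of characteristic different from $2$ and $3$. It includes the Fermat cubic threefold over $\QQ$ and all almost diagonal complex cubics of dimension at least two.

The second consists of the general complex cubic fourfolds of discriminant $18$. These fill a dense open subset of a divisor in the moduli space, and they have no associated K3 surface in general.

Both results rest on the fact that the tangent construction on a cubic containing a line factors through affine space.
\end{abstract}

\maketitle

\section{Introduction}

A variety is called \emph{retract rational} if the identity map of a dense open subset factors through an open subset of an affine space. For a smooth cubic hypersurface $\{F=0\}\subset\PP^n$ with $n\geq 3$, this asks for forms $R_0,\dots,R_n$ and $h$, with $F\nmid h$, such that
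\begin{equation}\label{E:retraction}
F(R_0,\dots,R_n)=0\qquad\text{and}\qquad R_i\equiv h\,x_i \pmod F .
\end{equation}
Such forms produce all solutions of $F=0$ outside a hypersurface, over all extensions of the ground field at once. A unirational parametrization need not do this.

Which cubics admit such a formula? For instance, does the Fermat threefold
\[
x_0^3+x_1^3+x_2^3+x_3^3+x_4^3=0,
\]
which is irrational by the theorem of Clemens and Griffiths \cite{CG}? (The answer is in Example \ref{X:fermat}.) Is there a divisor in the moduli space of cubic fourfolds whose general member is retract rational, although its very general member has no associated K3 surface?

We answer both questions affirmatively. Our first result concerns direct sums, that is, sums of forms in disjoint sets of variables.

\begin{theorema}[see Theorem \ref{T:sums}]\label{TA}
Let $X=\{F=0\}$ be a smooth cubic hypersurface over a field $k$ of characteristic different from $2$ and $3$, and suppose that $X$ contains a line defined over $k$. If $F$ is a direct sum of at least four forms, or if
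\[
F=ax^3+by^3+cz^3+dxyz+g(w_1,\dots,w_m),\qquad m\geq 1,
\]
then $X$ is retract rational over $k$.
\end{theorema}

The summands are otherwise arbitrary. Our second result requires no symmetry of the equation. It concerns Hassett's divisor $\cC_{18}$ of special cubic fourfolds of discriminant $18$ \cite{Hassett}.

\begin{theorema}[see Theorem \ref{T:18}]\label{TB}
The cubic fourfolds in a dense Zariski open subset of $\cC_{18}$ are retract rational.
\end{theorema}

Retract rationality follows from stable rationality and implies the existence of an integral decomposition of the diagonal. A very general complex cubic threefold has no such decomposition, by Engel, de Gaay Fortman and Schreieder \cite{EFS}. Voisin \cite{Voisin} constructed decompositions for many special cubics, among them the Fermat threefold and the special fourfolds of discriminant not divisible by $4$. Colliot-Th\'el\`ene \cite{CT} did so for the \emph{almost diagonal} complex cubics, which are the direct sums of forms in at most three variables. This was recently extended to cubics with one ternary summand \cite[Proposition 8.1]{stablyA1}. For unirational parametrizations of odd degree, see \cite{CT,odd}. These arguments work with zero-cycles and do not yield a retraction. Indeed, Colliot-Th\'el\`ene noted in \cite{CT} that no smooth complex cubic of odd dimension was known to be retract rational.

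The first examples are due to Tschinkel and Zhang \cite{TZ}, who found stably rational smooth cubics in every dimension at least three. Their conclusion is stronger than ours. Their method requires a fibration in quartic del Pezzo surfaces with one of a few special Galois actions, and we use no such fibration. To our knowledge, retract rationality was open for the Fermat cubic threefold, and even the decomposition of the diagonal is new for a sum of four general forms in many variables.

For fourfolds, rationality is known on the divisors $\cC_{14}$, $\cC_{26}$, $\cC_{38}$ and $\cC_{42}$; see \cite{RS1,RS2}. We know of no other Hassett divisor whose general member had been shown to be retract rational. Addington, Hassett, Tschinkel and V\'arilly-Alvarado \cite{AHTV} fibered the general member of $\cC_{18}$ in sextic del Pezzo surfaces, and found countably many divisors of $\cC_{18}$ whose general members are rational. The very general member of $\cC_{18}$ has no associated K3 surface \cite{Hassett} and is expected to be irrational. We do not decide whether the cubics in Theorems \ref{TA} and \ref{TB} are stably rational.

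The proofs use the chord and tangent calculus of Segre and Manin \cite{Manin}. We apply it to the set of points that can be reached from an affine space. This set is closed under chords and under specialization, and so behaves like the closure of the rational points in Swinnerton-Dyer's work on weak approximation \cite{SD}. The key step is Proposition \ref{P:tangent}: if the cubic contains a line, then this set contains the residual point of every tangent line at the generic point. This is a geometric form of the familiar fact that zero-cycles of degree zero on such a cubic are killed by $2$. It then remains to recover the generic point from such residual points. We do this with the automorphisms of a direct sum in Section \ref{S:sums}, and with the fibration of \cite{AHTV} in Section \ref{S:18}.

\subsection{Notation and conventions}
The ground field $k$ has characteristic different from $2$ and $3$, and varieties are geometrically integral. A \emph{function field} is a finitely generated, separably generated extension of $k$. A point $p\in X(L)$ is \emph{generic} if it maps $\Spec L$ to the generic point of $X$. For projective $X$, the \emph{specialization map} is
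\[
X\bigl(L((t))\bigr)=X\bigl(L[[t]]\bigr)\longrightarrow X(L).
\]
If $a\neq b$ are points of a cubic hypersurface $X$, and the line joining them is not contained in $X$, we write $a\circ b$ for the third point of intersection. The symbol $\sim$ denotes linear equivalence of divisors on a curve.

\subsection{Parametric points}
\begin{definition}
Let $X$ be a $k$-variety and let $L/k$ be any field extension. A point $p\in X(L)$ is \emph{parametric} if $p=\Phi(\xi)$ for some open subset $U\subset\AA^N_k$, some $k$-morphism $\Phi\colon U\to X$, and some $\xi\in U(L)$.
\end{definition}

We may always shrink $U$ around the image of $\xi$. Parametric points are preserved by $k$-morphisms of varieties and by $k$-homomorphisms of fields. Directly from the definitions,
\begin{equation}\label{E:criterion}
X \text{ is retract rational}\iff \text{the generic point of $X$ is parametric over } k(X).
\end{equation}
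If $X$ is a hypersurface, the rational map $\xi\colon X\dashrightarrow U$ extends to the ambient projective space. Composing the extension with $\Phi$ gives the forms in \eqref{E:retraction}.

\subsection{Cubic fourfolds of discriminant 18}\label{S:AHTV}
Let $k=\CC$. Write the points of $\PP^5$ as $[x:y]$ with $x,y\in\CC^3$, and put $\Pi_1=\{y=0\}$ and $\Pi_2=\{x=0\}$. A net of quadrics containing these two planes has the form
\[
Q_\lambda=x^tM_\lambda y,\qquad M_\lambda=\lambda_1M_1+\lambda_2M_2+\lambda_3M_3,
\]
where the $M_i$ are $3\times 3$ matrices. We write $Q_i=x^tM_iy$, and we let $B$ be the base scheme of the net. We use the following result.

\begin{theorem}[{\cite[Theorems 2 and 6]{AHTV} and their proofs}]\label{T:AHTV}
For a general such net, $B$ is the union of $\Pi_1$, $\Pi_2$ and a smooth elliptic ruled surface $T$ of degree $6$. A general cubic $X$ containing $T$ is smooth, and the net defines a morphism
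\[
\pi\colon X'=\Bl_TX\longrightarrow\PP^2
\]
whose general fiber is a smooth del Pezzo surface of degree $6$. The cubics obtained in this way are dense in $\cC_{18}$.
\end{theorem}

\section{First properties of parametric points}\label{S:first}

We start with a form of weak approximation, closely related to Saltman's lifting criterion for retract rationality \cite{Saltman}.

\begin{lemma}\label{L:specialization}
Let $X$ be a projective variety and let $L$ be a function field. If $p\in X\bigl(L((t))\bigr)$ is parametric, then so is its specialization $\bar p\in X(L)$.
\end{lemma}

\begin{proof}
Write $L=K(\alpha)$, where $K=k(s_1,\dots,s_r)$ is purely transcendental and $\alpha$ has a separable minimal polynomial $P\in K[u]$. Embed $K(u)$ in $L((t))$ by $u\mapsto\alpha+t$. The discrete valuation ring $A=K[u]_{(P)}$ maps into $L[[t]]$. This map is an isomorphism on residue fields, and it sends $P$ to a uniformizer because $P'(\alpha)\neq0$. Hence $K(u)$ is dense in $L((t))$.

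Write $p=\Phi(\xi)$ with $\Phi\colon U\to X$. The set $U\bigl(L((t))\bigr)$ is $t$-adically open in $L((t))^N$, the map $\Phi$ is continuous, and the fibers of the specialization map are open. So there is $\xi'\in U\bigl(K(u)\bigr)$ such that $\Phi(\xi')$ also specializes to $\bar p$.

Since $X$ is projective, $\Phi(\xi')$ extends to a morphism $\Spec A\to X$, whose restriction to $\Spec L$ is $\bar p$. Now $A$ is a local ring of $\AA^{r+1}_k$. The morphism therefore extends to an open subset of $\AA^{r+1}_k$, and $\bar p$ is parametric.
\end{proof}

\begin{corollary}\label{C:rational}
Let $W\to X$ be a morphism from a smooth $k$-rational variety to a projective variety, and let $L$ be a function field. Then the image of every point of $W(L)$ is parametric.
\end{corollary}

\begin{proof}
Choose a dense open subset $W_0\subset W$ isomorphic to an open subset of an affine space. At a point $w\in W(L)$, the completed local ring of $W_L$ is $L[[t_1,\dots,t_N]]$, and some nonzero element of it vanishes on the complement of $W_0$. That element stays nonzero under a substitution $t_i\mapsto t^{e_i}$ with suitable $e_i>0$. This gives an arc through $w$ whose generic point lies in $W_0\bigl(L((t))\bigr)$. The image of this generic point in $X$ is parametric, and Lemma \ref{L:specialization} applies.
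\end{proof}

For the rest of this section, $X=\{F=0\}\subset\PP^n$ is a smooth cubic hypersurface with $n\geq3$.

\begin{lemma}\label{L:chord}
Let $M/k$ be any field extension. Let $a\neq b$ be points of $X$ whose chord is not contained in $X$. Assume one of the following:
\begin{enumerate}
\item $a,b\in X(M)$, and both are parametric.
\item $a\in X(M')$ is parametric, where $M'/M$ is a quadratic extension, and $b$ is the conjugate of $a$.
\end{enumerate}
Then $a\circ b\in X(M)$ is parametric.
\end{lemma}

\begin{proof}
After clearing denominators, every parametric point has the form $[\Phi(\xi)]$, where $\Phi$ is a vector of polynomials over $k$ with $F(\Phi)=0$ and $\Phi(\xi)\neq0$. For vectors $A$ and $B$, write
\[
F(\mu A+\lambda B)=F_0\mu^3+F_1\mu^2\lambda+F_2\mu\lambda^2+F_3\lambda^3 .
\]

In case (1), let $A$ and $B$ be polynomial vectors, in separate sets of variables, that give $a$ and $b$. Then $F_0=F_3=0$, so $F$ vanishes identically on the polynomial vector $F_2A-F_1B$.

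In case (2), write $a=[\Phi(\xi)]$ with $\xi=\xi_0+\sqrt\delta\,\xi_1$, where $\xi_0$, $\xi_1$ and $\delta$ are defined over $M$. Regarding $\xi_0,\xi_1,\delta$ as indeterminates, we can expand
\[
\Phi(\xi_0\pm\sqrt\delta\,\xi_1)=A\pm\sqrt\delta\,B,
\]
where $A$ and $B$ are polynomial vectors over $k$ in $\xi_0,\xi_1,\delta$. Since $F(\Phi)=0$, we have
\[
F(\mu A+\lambda B)=(\lambda^2-\delta\mu^2)(F_2\mu+F_3\lambda).
\]
So $F$ vanishes identically on $F_3A-F_2B$.

In both cases, at the given $M$-values of the variables, $A$ and $B$ are linearly independent and span a line not contained in $X$. The vector we constructed is therefore nonzero there, and it represents $a\circ b$.
\end{proof}

\begin{prop}\label{P:tangent}
Suppose $X$ contains a line $\ell$ defined over $k$. Let $L$ be a function field and let $p\in X(L)$ be a generic point. Let $m\not\subset X$ be a line defined over $L$ with $m\cdot X=2p+q$. Then $q\in X(L)$ is parametric.
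\end{prop}

\begin{proof}
We first recall the classical parametrization of degree two attached to $\ell$. For vectors $u$ and $x$ in the affine cones over $\ell$ and $X$, we have
\[
F(u+\lambda x)=\lambda\,\varphi_x(u)+\lambda^2\,\psi_x(u),
\]
where $\varphi_x(u)=\sum x_i\,\partial_iF(u)$ is quadratic in $u$ and $\psi_x(u)=\sum u_i\,\partial_iF(x)$ is linear in $u$. Let $X^\circ\subset X$ be the open set where $\varphi_x$ has two distinct geometric zeros on $\ell$, neither of which is a zero of $\psi_x$.

We check that $X^\circ$ is nonempty. The quadratic forms $\partial_iF|_\ell$ have no common zero because $X$ is smooth. Hence the discriminant of $\varphi_x$ is a nonzero quadratic form in $x$, and it cannot vanish on the cubic $X$. Next, a common zero of $\varphi_x$ and $\psi_x$ gives a line in the conic residual to $\ell$ in the plane $\langle\ell,x\rangle$. These conics are the fibers of $\Bl_\ell X\to\PP^{n-2}$. The generic one is regular, hence smooth since the characteristic is not $2$, and so it contains no line.

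Let $M/k$ be any field extension, let $x\in X^\circ(M)$, and suppose that $\varphi_x$ has a zero $u\in\ell(M)$. Then $x$ is parametric. Indeed, the line $\langle u,x\rangle$ is tangent to $X$ at $u$, is not contained in $X$, and has residual point $x$. The total space of $T_X|_\ell$ is covered by affine spaces, and the residual point defines a morphism on the open set of nonzero tangent vectors whose line is not contained in $X$.

The generic point $p$ lies in $X^\circ(L)$. Let $\delta\in L^*$ be the discriminant of $\varphi_p$, and put $L'=L(\sqrt\delta)$. Since $X$ is smooth, there is an arc $\gamma\in X\bigl(L[[t]]\bigr)$ through $p$ with tangent line $m$. Represent it by a vector of power series
\[
\gamma(t)=A(t^2)+tB(t^2),\qquad m=\langle A(0),B(0)\rangle ,
\]
and consider the two points
\[
a_\pm=\gamma(\pm\sqrt\delta\,t)=A(\delta t^2)\pm\sqrt\delta\,t\,B(\delta t^2)\ \in\ X^\circ\bigl(L'((t))\bigr).
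\]
The form $\varphi_p$ has simple zeros defined over $L'$. By Hensel's lemma, each form $\varphi_{a_\pm}$ has a zero over $L'((t))$. Hence $a_+$ and $a_-$ are parametric.

These two points are distinct. They are defined over $L((t))$ if $L'=L$, and are conjugate over $L((t))$ otherwise. Their chord $\langle A(\delta t^2),B(\delta t^2)\rangle$ specializes to $m$. So it is not contained in $X$, and $a_+\circ a_-$ specializes to $q$. By Lemma \ref{L:chord}, the point $a_+\circ a_-\in X\bigl(L((t))\bigr)$ is parametric. By Lemma \ref{L:specialization}, so is $q$.
\end{proof}

\section{Retract rationality of direct sums}\label{S:sums}

The two cases of Theorem \ref{TA} are instances of a single statement.

\begin{theorem}\label{T:sums}
Let $x,y,z,w$ be four disjoint nonempty sets of variables, and let
\[
F=f_1(x)+f_2(y)+f_3(z)+\theta(x,y,z)+g(w),
\]
where $f_1,f_2,f_3,g$ are cubic forms over $k$ and $\theta$ is trilinear, possibly zero. If $X=\{F=0\}$ is smooth and contains a line defined over $k$, then $X$ is retract rational over $k$.
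\end{theorem}

Fix a primitive cube root of unity $\omega$. Put $L=k(\omega)(X)$, and let $\eta=[x:y:z:w]\in X(L)$ be the tautological generic point. Over $k(\omega)$, the cubic $X$ has the commuting automorphisms
\[
\rho=(\omega x,\omega y,\omega z,w),\qquad \tau=(x,\omega y,\omega^2z,w).
\]
For $i=0,1,2$, we put $\tau_i=\rho^i\tau$ and $p_i=\tau_i\eta$.

\begin{proof}[Proof of Theorem \ref{T:sums}]
We use the plane sections provided by Lemma \ref{L:planes} below.

The automorphism $\tau_i$ of the genus one curve $E_i$ has order $3$ and no fixed point. It is therefore a translation by a point of order $3$, and so
\[
\eta+\tau_i\eta\sim2\,\tau_i^2\eta\qquad\text{on }E_i.
\]
Thus $q_i:=\eta\circ p_i$ is the residual point of the tangent line to $E_i$ at $\tau_i^2\eta$. Since $\tau_i^2\eta$ is a generic point of $X$, Proposition \ref{P:tangent} shows that $q_0,q_1,q_2$ are parametric. By the same proposition, so is the residual point $q$ of the tangent line to $E$ at $\eta$.

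All four of these points lie on $E$. If $H$ is the class of a line section of $E$, then
\[
q_i\sim H-\eta-p_i,\qquad q\sim H-2\eta,\qquad p_0+p_1+p_2\sim H .
\]
In particular, the $q_i$ are distinct. For $\{i,j,l\}=\{0,1,2\}$, the point $r_i:=q_j\circ q_l$ is parametric by Lemma \ref{L:chord}, and
\[
r_i\sim H-q_j-q_l\sim2\eta-p_i .
\]
The $r_i$ are distinct, so we can choose $i$ with $r_i\neq q$. Then
\[
r_i\circ q\sim H-(2\eta-p_i)-(H-2\eta)\sim p_i .
\]
Hence $p_i=r_i\circ q$ is parametric.

Every $\sigma$ in the group $\langle\rho,\tau\rangle$ induces a $k(\omega)$-automorphism of $L$ that carries $\tau_i\eta$ to $\tau_i\sigma\eta$. It follows that the whole orbit of $\eta$ consists of parametric points of $X(L)$. If $\omega\in k$, then $L=k(X)$ and we conclude by \eqref{E:criterion}.

If $\omega\notin k$, the points $\rho\eta$ and $\rho^2\eta$ are conjugate over $k(X)$. Together with $\eta$, they lie on the line $\{[\lambda x:\lambda y:\lambda z:\mu w]\}$, on which $F$ restricts to $g(w)(\mu^3-\lambda^3)\neq0$. So $\eta=\rho\eta\circ\rho^2\eta$ is parametric over $k(X)$ by Lemma \ref{L:chord}(2), and \eqref{E:criterion} applies again.
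\end{proof}

\begin{lemma}\label{L:planes}
In the above situation, the following hold.
\begin{enumerate}
\item For each $i$, the points $\eta,\tau_i\eta,\tau_i^2\eta$ span a plane. It meets $X$ in a smooth cubic curve $E_i$ on which $\tau_i$ has no fixed point.
\item The points $p_0,p_1,p_2$ are distinct and collinear. Together with $\eta$, they span a plane that meets $X$ in a smooth cubic curve $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
None of $f_1,f_2,f_3,g$ is zero, since otherwise the corresponding coordinate subspace would lie in the singular locus of $X$. Put
\[
a=f_1(x),\quad b=f_2(y),\quad c=f_3(z),\quad d=\theta(x,y,z),\quad e=g(w),
\]
so that $a+b+c+d+e=0$. The properties of the curves in (1) and (2) are open conditions on $(a,b,c,d,e)$. It suffices to check each at one geometric point of the affine cone over $X$. Any choice of $x,y,z$ can be completed to such a point.

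(1) We treat $i=0$; the other cases differ by a permutation of the roles of $x,y,z$. The plane is $\{[\alpha x:\beta y:\gamma z:\alpha w]\}$, and $F$ restricts to
\[
(a+e)\alpha^3+b\beta^3+c\gamma^3+d\,\alpha\beta\gamma .
\]
The fixed points of $\tau_0$ in this plane are the three coordinate points. Take $x=0$ and $b=c=1$. The curve becomes $-2\alpha^3+\beta^3+\gamma^3=0$, which is smooth and avoids those points.

(2) The plane is $\{[(s+r)x:(s+\omega r)y:(s+\omega^2r)z:vw]\}$. In the coordinates $[s:r:v]$, we have $\eta=[1:0:1]$ and $p_i=[0:\omega^i:1]$. The form $F$ restricts to
\[
e\,(v^3-s^3-r^3)+3(a+\omega b+\omega^2c)\,s^2r+3(a+\omega^2b+\omega c)\,sr^2 .
\]
Take $a=b=c=1$. Replacing $x$ by $\omega x$ if necessary, we can assume that $d\neq-3$. Then $e\neq0$, and the curve is a Fermat cubic.
\end{proof}

\begin{corollary}\label{C:closed}
Let $k$ be algebraically closed. A smooth cubic hypersurface of dimension at least two is retract rational if its equation is a direct sum of at least four forms, or has a ternary direct summand. In particular, every almost diagonal smooth cubic of dimension at least two is retract rational.
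\end{corollary}

\begin{proof}
Such a cubic contains a line, and a smooth ternary cubic form can be put in Hesse form. So Theorem \ref{T:sums} gives the first statement. A smooth binary cubic form is a sum of two cubes. Hence an almost diagonal form either has a ternary summand or is a sum of cubes, and the second statement follows.
\end{proof}

\section{Retract rationality in discriminant 18}\label{S:18}

In this section $k=\CC$, and we keep the notation of \S\ref{S:AHTV}.

\begin{theorem}\label{T:18}
For a general net as in Theorem \ref{T:AHTV}, a general cubic fourfold $X$ containing $T$ is retract rational.
\end{theorem}

The word ``general'' will refer to finitely many nonempty Zariski open conditions on the net and the cubic. By Theorem \ref{T:AHTV}, the cubics that arise form a dense constructible subset of the irreducible variety $\cC_{18}$. So Theorem \ref{TB} follows from Theorem \ref{T:18}.

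Put $L=\CC(X)$, and let $\eta\in X(L)$ be the generic point. We identify $X\setminus B$ with an open subset of $X'$, on which $\pi=[Q_1:Q_2:Q_3]$.

\begin{proof}[Proof of Theorem \ref{T:18}]
By Proposition \ref{P:s} below, there is a parametric point $s\in(X\setminus B)(L)$ with $\pi(s)=\pi(\eta)$. Write $s=\Phi(\xi)$ with $\Phi\colon U\to X$. Let $\Omega\subset\PP^2$ be a dense open subset over which $\pi$ is a smooth family of sextic del Pezzo surfaces. After shrinking $U$, we can assume that $\Phi(U)\subset X\setminus B$ and $\pi\Phi(U)\subset\Omega$.

The variety $W=U\times_{\PP^2}X'$ is smooth and irreducible. Its generic fiber over $U$ is a sextic del Pezzo surface with a rational point, given by $\Phi$. Such a surface is rational over its field of definition \cite[\S\S29--30]{Manin}. Hence $W$ is rational. The point $(\xi,\eta)\in W(L)$ maps to $\eta$ under $W\to X'\to X$. By Corollary \ref{C:rational}, $\eta$ is parametric, and we conclude by \eqref{E:criterion}.
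\end{proof}

To find $s$, we use planes lying in the quadrics of the net. For $\lambda,\zeta\in\CC^3$ with $\det M_\lambda\neq0$, put
\begin{equation}\label{E:planes}
P_{\lambda,\zeta}=\{[x:y]\mid M_\lambda y=\zeta\times x\},
\end{equation}
where $\times$ is the cross product. This is a plane in the smooth quadric $\{Q_\lambda=0\}$. For fixed $\lambda$, these planes form a dense open subset of one of the two families of planes on that quadric. The plane $P_{\lambda,\zeta}$ is disjoint from $\Pi_2$. If $\zeta\neq0$, it meets $\Pi_1$ only at the point $o=[\zeta:0]$.

Let $c(x)$ be the determinant of the matrix with rows $x^tM_1$, $x^tM_2$, $x^tM_3$. For a general net, $c$ is a nonzero cubic form. It vanishes on $T$, because at a point of $B\setminus\Pi_1$ the vector $y$ is a nonzero element of the kernel of this matrix.

We call $(\lambda,\zeta)$, and the plane $P=P_{\lambda,\zeta}$, \emph{good} if $\det M_\lambda\neq0$, $c(\zeta)\neq0$, and $P\cap B$ is finite and reduced. The surface $B$ is a reduced complete intersection, so a general pair $(\lambda,\zeta)$ is good by Kleiman's transversality theorem \cite{Kleiman}, applied on the quadric $\{Q_\lambda=0\}$.

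On a good plane, the net cuts out a pencil of conics with four distinct base points, no three collinear:
\[
P\cap B=\{o\}\sqcup Z,\qquad Z=P\cap T,\qquad \deg Z=3 .
\]
For $p\in P\setminus B$, we denote by $\Gamma_p$ the conic of this pencil through $p$. The map $[Q_1:Q_2:Q_3]$ is constant on $\Gamma_p\setminus B$.

\begin{lemma}\label{L:good}
For general $X\supset T$, there is a good pair $(\lambda,\zeta)\in L^6$ such that $P=P_{\lambda,\zeta}$ contains $\eta$, the curves $C=X\cap P$ and $\Gamma_\eta$ are smooth, and
\[
C\cdot\Gamma_\eta=Z+2\eta+s
\]
for a point $s\in(X\setminus B)(L)$.
\end{lemma}

\begin{proof}
Let $Q=[Q_1:Q_2:Q_3]\colon\PP^5\setminus B\to\PP^2$. Let $K$ be the variety of pairs $(p,m)$, where $p$ is a point at which $Q$ is smooth and $m$ is a line tangent at $p$ to the fiber of $Q$. This is a $\PP^2$-bundle over an open subset of $\PP^5$, so it is irreducible of dimension $7$.

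Let $K'$ be the variety of pairs $(P,p)$, where $P$ is a good plane, $p\in P\setminus B$, and $\Gamma_p$ is smooth. A good plane lies on a unique quadric of the net, so it determines $[\lambda:\zeta]\in\PP^5$. Hence $K'$ is also irreducible of dimension $7$.

For $(P,p)\in K'$, each quadric of the net through $p$ either is $\{Q_\lambda=0\}$ or cuts out $\Gamma_p$ on $P$. In both cases it is smooth at $p$, so $Q$ is smooth at $p$. We thus obtain a morphism
\[
K'\longrightarrow K,\qquad (P,p)\longmapsto(p,m),\quad m=T_p\Gamma_p .
\]
It is injective. Indeed, $\{Q_\lambda=0\}$ is the only quadric of the net containing $m$, and a line on a smooth four-dimensional quadric lies in exactly one plane of each family. The morphism is therefore birational, and we identify a dense open subset $K_0\subset K$ with an open subset of $K'$.

Let $\cL$ be the vector space of cubic forms vanishing on $T$, and put
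\[
I=\{(F,p,m)\in\cL\times K\mid F|_m\text{ vanishes to order at least $2$ at }p\}.
\]
The products of the $Q_i$ with linear forms lie in $\cL$, and they separate tangent vectors outside $B$. So $I$ is a vector bundle over $K$, and is irreducible of dimension $\dim\cL+5$. Let $I_0\subset I$ be the open subset where $(p,m)\in K_0$, the curve $C=\{F=0\}\cap P$ is smooth, and the point $s$ defined by $C\cdot\Gamma_p=Z+2p+s$ is not in $B$.

We claim that $I_0$ is nonempty. Fix $(P,p)\in K_0$. Every cubic on $P$ through the four base points lies in the ideal of the pencil of conics, and so is the restriction of an element of $\cL$. The form $c\in\cL$ does not vanish at $o$. Hence $\cL$ restricts onto the space of all cubics on $P$ through $Z$.

Now choose any $s\in\Gamma_p\setminus B$. Since $\Gamma_p$ is a smooth conic, some cubic form $G$ cuts out $Z+2p+s$ on it. So does $G+l\gamma$, where $\gamma$ is the equation of $\Gamma_p$ and $l$ is any linear form. For general $l$, this cubic is smooth off $\Gamma_p$ by Bertini's theorem. It is smooth at its finitely many points on $\Gamma_p$ because $d\gamma\neq0$ there. This proves the claim.

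It follows that for general $F\in\cL$, the fiber of $I\setminus I_0$ over $F$ has dimension at most $4$. On the other hand, the fiber of $I$ over $F$ contains the $\PP^1$-bundle of tangent directions to the fibers of $\pi$, taken over the open subset of $X\setminus B$ where $\pi$ is smooth. This bundle is irreducible of dimension $5$, so it meets $I_0$ in a dense open subset. Its fiber over $\eta$ is $\PP^1_L$. Since $L$ is infinite, that fiber has an $L$-point in $I_0$, which gives the required plane.
\end{proof}

\begin{prop}\label{P:s}
The point $s$ of Lemma \ref{L:good} is parametric, and $\pi(s)=\pi(\eta)$.
\end{prop}

\begin{proof}
The equality holds because $s$ and $\eta$ both lie on $\Gamma_\eta\setminus B$.

Let $m$ be the common tangent line of $C$ and $\Gamma_\eta$ at $\eta$, and write $m\cdot C=2\eta+r$. The cubic $X$ contains a line defined over $\CC$, so $r$ is parametric by Proposition \ref{P:tangent}. The line $m$ meets $\Gamma_\eta$ only at $\eta$, while $P\cap B\subset\Gamma_\eta$. Hence $r\notin B$. If $H$ is the class of a line section of $C$, then
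\begin{equation}\label{E:translation}
s\sim2H-Z-2\eta\sim r+H-Z .
\end{equation}
We will show that the right-hand side depends on $r$ and on free parameters only.

For a fixed point $[x:y]\notin B$, the condition $M_\lambda y=\zeta\times x$ in \eqref{E:planes} consists of three \emph{linear} equations in $(\lambda,\zeta)\in\CC^6$. They are independent. Indeed, $x\neq0$, so the vectors $\zeta\times x$ fill the plane $\{v\mid x^tv=0\}$, while $x^tM_\lambda y\neq0$ for some $\lambda$. The solutions therefore form a vector bundle $V\to X\setminus B$ of rank three.

Let $V_0\subset V$ be the open subset where $(\lambda,\zeta)$ is good and $X\cap P_{\lambda,\zeta}$ is smooth. Over $V_0$, the curves $X\cap P_{\lambda,\zeta}$ form a smooth family of genus one. This family has a tautological section $\sigma$ and a relative divisor $Z$ of degree three. The line bundle $\cO(1)(\sigma-Z)$ has degree one on the fibers, so it determines a second section. Mapping that section to $X$, we obtain a morphism
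\[
\Psi\colon V_0\longrightarrow X .
\]
By \eqref{E:translation}, we have $s=\Psi(r,\lambda,\zeta)$.

Finally, write $r=\Phi(\xi)$ with $\Phi\colon U\to X\setminus B$, and shrink $U$ so that $\Phi^*V$ is trivial. The preimage of $V_0$ in $\Phi^*V\simeq U\times\AA^3$ is an open subset of an affine space. It has an $L$-point mapping to $(r,\lambda,\zeta)$, and hence to $s$. So $s$ is parametric.
\end{proof}

\section{Examples}\label{S:examples}

\begin{example}[Fermat cubics]\label{X:fermat}
For every $n\geq3$, the cubic $x_0^3+\dots+x_n^3=0$ contains the line
\[
x_0+x_1=x_2+x_3=x_4=\dots=x_n=0 .
\]
By Theorem \ref{T:sums}, it is retract rational over every field of characteristic different from $2$ and $3$. In particular, the Fermat threefold of the introduction admits forms as in \eqref{E:retraction} with rational coefficients, although it is not rational even over $\CC$.
\end{example}

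\begin{example}[Sums of four cubes]
Let $a\in\QQ^*$. The projective closure of
\[
x_1^3+x_2^3+x_3^3+x_4^3=a
\]
is a smooth diagonal cubic with a rational line at infinity. Hence there are rational functions $R_1,\dots,R_4\in\QQ(t_1,\dots,t_4)$ with
\[
R_1^3+R_2^3+R_3^3+R_4^3=a
\]
that restrict to the identity on a dense open subset of this threefold. A single formula thus gives all representations of $a$ as a sum of four rational cubes, apart from those in a proper closed subset.
\end{example}

\begin{example}[The hypotheses of Theorem \ref{TA}]
A rational point cannot replace the line. Suppose $k$ has characteristic zero and contains $\omega$, and let $a\in k$ be a non-cube. The surface
\[
x^3+y^3+z^3+aw^3=0
\]
is a direct sum of four forms and has a rational point. Its Brauer group modulo constants is $(\ZZ/3)^2$ \cite[\S45]{Manin}, so it is not retract rational.

The line alone does not suffice either. A very general complex cubic threefold contains lines, and it is not retract rational by \cite{EFS}.
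\end{example}

\end{document}
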